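# Non-uniqueness of entropy solutions for the compressible Navier–Stokes equations with degenerate viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the unforced barotropic Navier–Stokes equations with viscosity proportional to the density, in two and three dimensions and for every adiabatic exponent $\gamma>1$. This includes the viscous shallow water system. We construct $C^\infty$ initial data, containing vacuum and of arbitrarily small energy, that give rise to a continuum of weak solutions. All of them have continuous density and bounded velocity. All satisfy the local energy inequality, the Bresch–Desjardins entropy inequality and every $\kappa$-entropy inequality. Two of them coincide for a positive time and later occupy disjoint regions of space.

## 1. Introduction

Let $\mu,a>0$ and $\gamma>1$, and let $\Omega$ be $\mathbb T^2$, $\mathbb T^3$ or $\mathbb R^2$. We study

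$$
\partial_t\rho+\operatorname{div}(\rho\mathbf u)=0,\qquad 
\partial_t(\rho\mathbf u)+\operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla p=2\mu\operatorname{div}(\rho D\mathbf u),\qquad p=a\rho^\gamma, \tag{1}
$$

where $D\mathbf u$ is the symmetric part of $\nabla\mathbf u$. In two dimensions with $\gamma=2$, this is the viscous shallow water system.

### Entropy solutions

We impose all the usual admissibility conditions at once, which strengthens a non-uniqueness theorem.

**Definition.** An *entropy solution* is a pair $(\rho,\mathbf u)$ with $\rho\ge0$, $\mathbf u=0$ on $\{\rho=0\}$, $\sqrt\rho\in L^\infty_tH^1_x$, $\rho\in L_t^\infty L_x^\gamma$ and $\sqrt\rho\,\mathbf u\in L^\infty_tL^2_x$, which has the following four properties.

**(E1) Weak formulation.** There is $\mathbb M\in L^2_{t,x}$, vanishing on $\{\rho=0\}$, such that
$$\nabla(\rho\mathbf u)=\sqrt\rho\,\mathbb M+2\sqrt\rho\,\mathbf u\otimes\nabla\sqrt\rho .$$
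Thus $\mathbb M$ stands for $\sqrt\rho\,\nabla\mathbf u$. Let $\mathbb S$ and $\mathbb A$ be its symmetric and antisymmetric parts. Equations (1) and the initial conditions hold in distributions, with $\rho D\mathbf u=\sqrt\rho\,\mathbb S$.

**(E2) $\kappa$-entropy inequalities.** For every $\kappa\in[0,1]$ and almost every $t$, we have $\mathcal E_\kappa(t)+\int_0^t\mathcal D_\kappa\le\mathcal E_\kappa(0)$, where
$$
\mathcal E_\kappa=\int \tfrac{1-\kappa}2|\sqrt\rho\,\mathbf u|^2+\tfrac\kappa2|\sqrt\rho\,\mathbf u+4\mu\nabla\sqrt\rho|^2+\tfrac p{\gamma-1}\,dx,
$$
$$
\mathcal D_\kappa=2\mu\int(1-\kappa)|\mathbb S|^2+\kappa|\mathbb A|^2+4\kappa p'(\rho)|\nabla\sqrt\rho|^2\,dx .
$$

**(E3) Local energy inequality.** With $e=\frac12\rho|\mathbf u|^2+\frac p{\gamma-1}$,
$$\partial_te+\operatorname{div}\big((e+p)\mathbf u-2\mu\sqrt\rho\,\mathbb S\mathbf u\big)+2\mu|\mathbb S|^2\le0 .$$

**(E4) Renormalization.** There is $K$ such that, for all $\varphi\in W^{2,\infty}$ and $\psi\in W^{1,\infty}$, the distributions
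$$
\partial_t(\rho\varphi(\mathbf u))+\operatorname{div}\big(\rho\mathbf u\varphi(\mathbf u)-2\mu\sqrt\rho\,\mathbb S\varphi'(\mathbf u)\big)+\varphi'(\mathbf u)\cdot\nabla p,
\qquad
\nabla(\psi(\mathbf u)\rho\mathbf u)-\psi(\mathbf u)\nabla(\rho\mathbf u)
$$
are measures of mass at most $K\|\varphi''\|_\infty$ and $K\|\psi'\|_\infty$ respectively.

In (E2), $\kappa=0$ gives the energy inequality and $\kappa=1$ the Bresch–Desjardins (BD) inequality [BD]. The intermediate cases are the $\kappa$-entropy inequalities of [BDZ, BNV]. Condition (E4) is the renormalization property of [LV].

### Previous results

Global weak solutions with finite energy and BD entropy were constructed by Vasseur–Yu [VY] and Li–Xin [LX]. The theory was extended by Lacroix-Violet–Vasseur [LV] and Bresch–Vasseur–Yu [BVY]. All these results allow vacuum in the data.

Uniqueness is known only under additional assumptions. Bresch, Noble and Vila [BNV] proved that a $\kappa$-entropy solution coincides with any strong solution of positive density that has the same data. Haspot [Ha] had obtained a related result in one dimension. Huang, Lei and Meng [HLM] obtained unique global classical solutions in a disc, for rotationally symmetric data with swirl and positive density.

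Non-uniqueness is known for other models.

- For compressible flow with constant viscosity, Hoff and Serre [HS] showed that a vacuum cavity destroys continuous dependence. In that model the vacuum transmits viscous stress, which it does not do in (1).
- Also for constant viscosity, Li–Qu–Zhang [LQZ] and Huang–Zhou [HZ] constructed non-unique distributional solutions by convex integration, with no energy inequality.
- For incompressible flow, Leray–Hopf solutions are non-unique with a singular force [ABC], and without a force from a singular datum [HWY].

To my knowledge, it was open whether solutions of (1) satisfying the energy and BD inequalities are unique, even for rough data.

### The result

**Theorem.** Let $\mu,a>0$, $\gamma>1$ and $\Omega\in\{\mathbb T^2,\mathbb T^3,\mathbb R^2\}$. There exist $T_*>0$, data with $\rho_0,\sqrt{\rho_0},\mathbf u_0\in C_c^\infty(\Omega)$, and entropy solutions $(\rho^\alpha,\mathbf u^\alpha)$, $\alpha\in\{0,1\}^{\mathbb N}$, of (1) on $[0,2T_*]$ with these data, such that:

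1. Each $\rho^\alpha$ is continuous and each $\mathbf u^\alpha$ is bounded.
2. All the solutions coincide on $[0,T_*]$.
3. The densities $\rho^\alpha(2T_*)$ are pairwise distinct.
4. For the two constant sequences $\mathbf 0$ and $\mathbf 1$, the densities differ at every time in $(T_*,2T_*]$, and $\rho^{\mathbf 0}(2T_*)\,\rho^{\mathbf 1}(2T_*)\equiv0$.

The initial entropies $\mathcal E_\kappa(0)$, and any prescribed $C^N$ norm of $\rho_0$, can be made arbitrarily small.

Thus the weak–strong uniqueness of [BNV] cannot be upgraded to uniqueness of weak solutions, even for smooth data and bounded solutions. The initial density vanishes on an open set, and I make no claim about data with $\inf\rho_0>0$. The flows are rotationally symmetric, and in view of [HLM] one should not expect a smooth example without vacuum in that class.

### The mechanism

The fluid consists of infinitely many thin, concentric, rotating rings. Left to themselves, rings $j$ and $j+1$ would graze each other at a time that increases with $j$. When two rings touch, viscosity equalizes their angular velocities and they stick together. This deflects ring $j+1$ enough that it misses ring $j+2$.

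So ring $j$ hits ring $j+1$ exactly when it has not been hit by ring $j-1$. If the collision times accumulate from the right, there is no first collision. Then both the even pairs and the odd pairs give consistent evolutions.

The use of collisions accumulating backward in time comes from the work of Bressan and Nguyen [BN] on sticky point particles. Here sticking has to be derived from the viscous equations. Our main tool is the classical effective velocity, whose equation with swirl also appears in [HLM]. The density at the contact records the accumulated impulse, much as in Maury's gluey particle model [Ma].

## 2. Rotationally symmetric flows

**Normalization.** If $(\rho,\mathbf u)$ solves (1) with $2\mu=1$, then $(\rho,R\tau\mathbf u)(\tau t,x/R)$ solves it with $2\mu=R^2\tau$ and with $a$ multiplied by $R^2\tau^2$. It therefore suffices to treat $2\mu=1$ and arbitrary $a$, with solutions on $\mathbb R^2$ supported in $\{1/2<|x|<2\}$. Taking $R$ small places them in $\mathbb T^2$. For $\mathbb T^3$ we take them independent of $x_3$, with $u_3=0$.

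We use the time interval $[-T,T]$, so the initial time is $-T$. The constants in $C$ and $O(\cdot)$ are absolute, and in particular independent of $T$. The number $T$ is fixed small in terms of these constants.

**Mass coordinates.** Write $\mathbf u=u\,e_r+r\omega\,e_r^\perp$ and $P=r\rho$. Use the Lagrangian mass coordinate $dm=P\,dr$, so that $P=1/r_m$ and $\partial_r=P\partial_m$. Where $\rho>0$, system (1) becomes

$$
r_t=u,\qquad u_t=(P^2u_m-rp)_m+r\omega^2-\frac u{r^2}+\frac pP,\qquad (r^2\omega)_t=\tfrac12(r^2P^2\omega_m)_m . \tag{2}
$$

A *body* is a solution of (2) on a compact mass interval $I$, with $r,P>0$, which satisfies the stress-free conditions

$$P^2u_m=rp,\qquad \omega_m=0\qquad\text{on }\partial I, \tag{3}$$

and has the regularity $P\in C_tH^1$ and $u,\omega\in L_t^2H^2\cap H^1_tL^2$.

We use the standard local theory for such non-degenerate one-dimensional problems (cf. [AKM, Chapter 2]). Data with $r,P>0$ and $P,u,\omega\in H^1(I)$ generate a unique body. It continues as long as these $H^1$ norms, $1/r$ and $1/P$ remain bounded. This follows by contraction from maximal $L^2$ regularity for the linear Neumann problem, since $r$ stays close to its initial value in $H^2$ for a short time.

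From $P=1/r_m$ we get $P_t=-P^2u_m$. Hence

$$P^2u_m-rp=-(P_t+rp). \tag{4}$$

It follows that the effective velocity $v=u+\rho_r/\rho=u+P_m-1/r$ satisfies

$$v_t=r\omega^2-rp_m=r\omega^2-p'(\rho)(v-u). \tag{5}$$

**Lemma 1.** For a body, with all integrals taken over the region it occupies,
$$\frac{d}{dt}\mathcal E_\kappa+\mathcal D_\kappa=2\pi\kappa\,\big[\rho r^2\omega^2-rpu\big]_{\partial I}.$$

*Proof.* Both sides are affine in $\kappa$, and the case $\kappa=0$ is the energy identity with stress-free boundary. For $\kappa=1$, put $w=r\omega$. Equations (2)–(5) give
$$
\frac d{dt}\int\frac{v^2}2dm=\int v\Big(\frac{w^2}r-\frac{p_r}\rho\Big)dm,\qquad 
\frac d{dt}\int\frac{p\,dm}{(\gamma-1)\rho}=\int \frac{up_r}\rho dm-[rpu],
$$
$$
\frac d{dt}\int\frac{w^2}2dm=-\int\frac{uw^2}rdm-\frac12\int\Big(w_r-\frac wr\Big)^2dm .
$$
Add these identities. Then use $|\mathbb A|^2=\frac12\rho(w_r+w/r)^2$ and
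$$\int(v-u)\frac{w^2}r\,dm=\int\rho_rw^2dr=[\rho w^2]-2\int \frac{ww_r}r\,dm. \qquad\square$$

## 3. The initial data

Dropping diffusion and pressure in (2) leaves the equations of an infinitely thin ring:

$$\dot r=u,\qquad \dot u=r\omega^2-u/r^2,\qquad\dot\omega=-2u\omega/r. \tag{6}$$

When the conserved quantity $r^2\omega$ equals $\sqrt{1+s}$, they reduce to
$$\ddot r=F(r,\dot r,s):=(1+s)r^{-3}-\dot r\,r^{-2}.$$

### A family of grazing trajectories

Let $\sigma_n=2^{-n}T$ for $n\ge1$. Choose $0\le f\in C_c^\infty(\mathbb R)$ with
$$\{f>0\}=\bigcup_{n\ge1}(\sigma_{n+1},\sigma_n),\qquad |f'|\le T .$$
Then $f(s)\le T|s|$ and $f\le T^2$. We may multiply $f$ by a small constant, so $\sup f$ can be taken as small as we like in terms of $a,\gamma,T$.

Solve
$$\xi'=\zeta-\tfrac1{12}f(s)^4,\qquad \zeta'=F(\xi,\zeta,s),\qquad(\xi,\zeta)(0)=(1,0).$$
For $|t|,|s|\le T$, define $X(t,s)$ by
$$X_{tt}=F(X,X_t,s),\qquad (X,X_t)(s,s)=(\xi,\zeta)(s).$$
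Put $\Lambda=\sqrt{1+s}/X^2$. Then $\mathbf X=(X,X_t,\Lambda)=(1,0,1)+O(T)$ solves (6).

Let $Y=\partial_sX$. Differentiating the conditions at $t=s$ gives $Y(s,s)=-f(s)^4/12$ and $Y_t(s,s)=0$. Moreover $Y_{tt}=X^{-3}+O(|Y|+|Y_t|)$. By Gronwall's lemma $|Y|+|Y_t|=O(T)$, and therefore

$$
Y_{tt}=1+O(T),\qquad Y_t=(1+O(T))(t-s),\qquad Y=\tfrac12(1+O(T))(t-s)^2-\tfrac1{12}f(s)^4. \tag{7}
$$

In particular, $Y(-T,s)\ge T^2/10$ for $s\in[-T/2,T]$. So we can define smooth functions $u_0,\omega_0$ on the interval $X(-T,[-T/2,T])$ by
$$(u_0,\omega_0)(X(-T,s))=(X_t,\Lambda)(-T,s).$$
On that interval $|u_0'|+|\omega_0'|\le CT^{-2}$. Extend them to functions in $C_c^\infty((1/2,2))$, and set $\mathbf u_0=u_0e_r+r\omega_0e_r^\perp$.

### The rings

The map $s\mapsto s+f(s)^2$ is an increasing diffeomorphism of each interval $(\sigma_{n+1},\sigma_n)$. In each of them fix an orbit $(s_j)_{j\in\mathbb Z}$, called *block $n$*. It tends to $\sigma_{n+1}$ as $j\to-\infty$ and to $\sigma_n$ as $j\to+\infty$. We suppress the index $n$ and set

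$$
h_j=s_{j+1}-s_j=f(s_j)^2,\qquad \ell_j=h_j^5,\qquad M_j=e^{-1/f(s_j)},\qquad \mathbf X_j(t)=\mathbf X(t,s_j).
$$

Note that $h_j\le T^2s_j^2\le T^4$. On $[s_j,s_{j+1}]$ we have $|f-f(s_j)|\le Tf(s_j)^2$. Hence the ratios of consecutive $h_j$, of consecutive $\ell_j$, and of consecutive $M_j$ are all $1+O(T)$.

Introduce the rescaled time and the gap
$$\theta_j=\frac{t-\bar s_j}{h_j},\qquad \bar s_j=\frac{s_j+s_{j+1}}2,\qquad g_j=X_{j+1}-X_j .$$
Integrating (7) over $[s_j,s_{j+1}]$ gives

$$
\begin{gathered}
g_j=h_j^3\Big(\tfrac12\theta_j^2-\tfrac1{24}+O(T)(1+\theta_j^2)\Big),\\
\dot g_j=h_j^2\big(\theta_j+O(T)(1+|\theta_j|)\big),\qquad \ddot g_j=h_j(1+O(T)).
\end{gathered}\tag{8}
$$

So neighbouring trajectories overlap slightly near $t=\bar s_j$.

Let $b(y)$ be proportional to $\exp(-1/(1-y^2))$ on $(-1,1)$ and zero elsewhere, with $\int b=1$. Define

$$r\rho_0(r)=P_0(r)=\sum_{n,j}\frac{M_j}{\ell_j}\,b\Big(\frac{r-X_j(-T)}{\ell_j}\Big).$$

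The summands are the *rings*. Their supports are disjoint, because $g_j(-T)\ge T^2h_j/10$. We have $\sum_{n,j}h_j\le T$, and $M_j=\exp(-h_j^{-1/2})$ decays faster than every power of $h_j$. Hence the series for $\rho_0$ and $\sqrt{\rho_0}$ converge in every $C^N$. Their $C^N$ norms and the initial entropies tend to zero with $\sup f$.

## 4. Reduction to one pair of rings

Write $\theta_\pm=\max(\pm\theta,0)$ and $\bar X_j=\frac12(X_j+X_{j+1})$. The following proposition says that, after colliding, two neighbouring rings stay close to the midpoint of their free trajectories.

**Proposition 2.** There is an absolute constant $C_*$ with the following property. For each block and each $j$, there is an entropy solution $U_j$ on $[-T,T]\times\mathbb R^2$ whose initial density consists of rings $j$ and $j+1$, with initial velocity $\mathbf u_0$. Its density is continuous and at most $CM_j/\ell_j$, and its velocity is at most $C$. At time $t$ it is supported in the annulus

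$$|r-\bar X_j(t)|\le W_j(t):=h_j^3\Big(\tfrac14(\theta_j)_-^2+C_*\sqrt T\,(1+\theta_j^2)\Big). \tag{9}$$

The constant $K$ in (E4) is at most $C$ times the initial value of $\mathcal E_{1/2}$. For $t\le0$, $U_j$ is the sum of two disjointly supported pieces $V_j$ and $V_{j+1}$, where $V_i$ is the same in $U_{i-1}$ and in $U_i$.

**Proof of the Theorem.** We first show that the annuli (9) with indices $j$ and $j+2$ never meet. Put $\theta=\theta_j$. For $i=1,2$ we have $\theta_{j+i}=\theta-i+O(T)(1+|\theta|)$. Also
$$\bar X_{j+2}-\bar X_j=\tfrac12g_j+g_{j+1}+\tfrac12g_{j+2}.$$
Thus (8) gives

$$
\frac{\bar X_{j+2}-\bar X_j-W_j-W_{j+2}}{h_j^3}\ \ge\ \tfrac14\theta_+^2+\tfrac12(\theta-1)^2-\tfrac1{12}-C\sqrt T(1+\theta^2).
$$

The function $\frac14\theta_+^2+\frac12(\theta-1)^2$ has minimum $\frac16$ and grows quadratically in both directions. For small $T$, the right side is therefore positive for all $\theta$.

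So at each time, the annuli of one parity in block $n$ are disjoint and increase with $j$. Since $W_j\le Ch_j$, they converge to the circles of radii $X(t,\sigma_{n+1})$ and $X(t,\sigma_n)$ as $j\to-\infty$ and $j\to+\infty$. They lie strictly between these circles. Hence annuli from different blocks never meet either.

Given $\alpha\in\{0,1\}^{\mathbb N}$, select in block $n$ the solutions $U_j$ with $j\equiv\alpha_n \pmod 2$. Let $(\rho^\alpha,\mathbf u^\alpha)$ be the sum of all the selected solutions. Each ring is used exactly once, so the initial data are $(\rho_0,\rho_0\mathbf u_0)$.

The supports are disjoint, so every term in (E1)–(E4) is the sum of the corresponding terms for the $U_j$. These sums converge, because the densities and velocities are uniformly bounded and the masses and initial entropies are summable. Thus $(\rho^\alpha,\mathbf u^\alpha)$ is an entropy solution. The series for $\rho^\alpha$ converges uniformly, which proves item 1. For $t\le0$ the solution is $\sum V_i$, which proves item 2.

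Finally, let $t\ge2\sigma_n$. In block $n$ we then have $\theta_j\ge\sigma_n/h_j\ge T^{-2}$, and so
$$\bar X_{j+1}-\bar X_j\ge\tfrac14h_j^3\theta_j^2>W_j+W_{j+1}.$$
At such a time all the annuli of block $n$, of both parities, are pairwise disjoint. The two choices of $\alpha_n$ therefore put the positive mass of block $n$ in disjoint sets. Since $2\sigma_n\le T$ and $\sigma_n\to0$, items 3 and 4 follow. $\square$

The rest of the paper proves Proposition 2.

## 5. Approximate solutions for a pair

Fix a block and an index $j$. Write $h,\ell,\theta,\bar s,g,\bar X$ without the index, and set
$$t_0=\bar s-h>0,\qquad \Theta=\theta+2 .$$
The time $t_0$ corresponds to $\theta=-1$. For $t\ge t_0$ we have $\Theta\ge1$ and $t-t_0\le h\Theta\le2T$. By (8), $g\ge h^3/3$ on $[-T,t_0]$.

For small $\varepsilon>0$ we make a construction in two stages.

- **Stage 1, on $[-T,t_0]$.** Add $\varepsilon$ to $P_0$ on the closed support of each of the two rings. Evolve each ring as a separate body, with initial velocity $\mathbf u_0$.
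- **Stage 2, on $[t_0,T]$.** At time $t_0$, fill the gap between the rings by interpolating $P,u,\omega$ linearly in $r$. Call the added fluid the *filler*. Evolve the union as one body.

In Sections 5 and 6 we divide $\rho$, $P$, $m$ and $\varepsilon$ by $M_j$. The only effect on the equations is to replace $a$ by $\tilde a=aM_j^{\gamma-1}$. Both rings then have mass $1+O(T)$. By taking $\sup f$ small we ensure

$$C_\gamma\,\tilde a\,\ell^{-2\gamma}\le\ell \tag{10}$$

for the finitely many constants $C_\gamma$, depending only on $\gamma$, that occur below. The symbol $o(1)$ refers to $\varepsilon\to0$ with everything else fixed.

On the rings, let $P^0(m)$ be the value of $P$ at time $-T$. On each ring it increases from $\varepsilon$ to a peak of height $O(1/\ell)$ and then decreases to $\varepsilon$. We also have $\int dm/P^0\le C\ell$. Since $\int|b'|^qb^{1-q}<\infty$,

$$\|P^0_m\|_{L^q(dm)}\le C_q/\ell\qquad(1\le q<\infty). \tag{11}$$

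On the filler we use the convention $P_m^0=0$.

**Lemma 3.** For small $\varepsilon$ both stages can be completed, and the following hold.

**(a)** At the free boundaries $P=\varepsilon(1-o(1))$. Everywhere $P\le C/\ell$ and $p+p/P+p'(\rho)\le\ell$. There is a function $E(t,m)\in[\frac12,1]$ such that
$$P_m=E\,P^0_m+O(1). \tag{12}$$

**(b)** For $t\le t_0$ and $i=j,j+1$, we have $|(r,u,\omega)-\mathbf X_i|\le Ch^4$ on ring $i$.

**(c)** For $t\ge t_0$, on the whole body,
$$|\omega-\Lambda_j|\le Ch,\qquad |u-\dot X_j|\le Ch^2\Theta,\qquad|r-X_j|\le Ch^3\Theta^2 .$$

*Proof.* We treat the two stages in turn by the same continuity argument. Let $t_a$ be the starting time of the stage. Let $\mathbf X=(X,\dot X,\Lambda)$ be the ring's own trajectory in Stage 1, and $\mathbf X_j$ in Stage 2. Work on a time interval on which

$$|r-1|\le\tfrac14,\qquad|u|\le1,\qquad|\omega|\le2,\qquad P\le\ell^{-2}. \tag{13}$$

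*Density.* The pressure bounds in (a) follow from (10) and (13). At a free boundary, (3) and (4) give $P_t=-\tilde a r^{1-\gamma}P^\gamma$, so $P=\varepsilon(1-o(1))$ there.

Once Stage 1 is complete, (b) shows that the gap at $t_0$ has width at least $h^3/4$. The filler therefore starts with mass $O(\varepsilon)$ and with $P_m=P_r/P=o(1)$.

Now integrate (5), from $-T$ on the rings and from $t_0$ on the filler. This gives (12) with $E=\exp(-\int p'(\rho)\,dt)$. Integrating (12) in $m$ gives $P\le C/\ell$.

*Removing the pressure.* Integrating from the inner boundary of the body, set
$$\Psi=\int \frac{rp}{P^2}\,dm=\tilde a\int\rho^{\gamma-1}dr,\qquad z=u-\Psi .$$
Then $z_m=0$ on $\partial I$, and

$$z_t=(P^2z_m)_m+r\omega^2-\frac u{r^2}+\frac pP-\Psi_t. \tag{14}$$

Using $P_t=-P^2u_m$, we compute
$$\Psi_t=\tilde a(1-\gamma)\int\rho^{\gamma-1}\frac ur\,dr+\tilde a(2-\gamma)\int\rho^{\gamma-1}u_r\,dr .$$
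Integrate the last term by parts. With $q=\max(2,1/(\gamma-1))$, Hölder's inequality, (11) and (12) give
$$
\int|(\rho^{\gamma-1})_r|\,dr\le C_\gamma\|\rho\|_\infty^{\gamma-1-1/q}\,\|P_m-1/r\|_{L^q(dm)}\le C_\gamma\ell^{-\gamma}.
$$
Hence $|\Psi|+|\Psi_t|\le\ell$ by (10).

*Maximum principle.* The angular velocity satisfies

$$\omega_t=\frac1{2r^2}(r^2P^2\omega_m)_m-\frac{2u\omega}r, \tag{15}$$

also with Neumann conditions. Let $N(t)=\|(r,u,\omega)-\mathbf X\|_\infty$. Subtract (6) from (14) and (15). The resulting source terms are $O(N+\ell)$. The maximum principle, together with $r_t=u$, gives
$$N(t)\le CN(t_a)+C\ell+C\int_{t_a}^tN .$$
Thus $N(t)\le C(N(t_a)+\ell)$.

In Stage 1 we have $N(-T)\le C\ell T^{-2}\le Ch^4$, which proves (b). In Stage 2, (b) and (8) show that at time $t_0$ the deviations of $r,u,\omega$ from $\mathbf X_j$ are $O(h^3)$, $O(h^2)$ and $O(h)$ respectively. So $N\le Ch$. Applying the maximum principle to (14) once more gives $|u-\dot X_j|\le Ch^2+Ch(t-t_0)$. Integrating in time gives the rest of (c). In both stages these bounds strictly improve (13).

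*Continuation.* For fixed $\varepsilon$, (12) bounds $\partial_r\log P=P_m$. The body has width at most one, and $P\ge\varepsilon/2$ on its boundary. Hence $P$ is bounded below. Equations (14) and (15) are then uniformly parabolic, with coefficients Lipschitz in $m$ and bounded sources. Testing them with $z_{mm}$ and $\omega_{mm}$ bounds the $H^1$ norms. The body therefore continues to the end of the stage. $\square$

## 6. Colliding rings stick

**Lemma 4.** For small $\varepsilon$, the approximate solution is supported in the annulus (9).

*Proof.* For $t\le t_0$ this follows from (8) and Lemma 3(b). Let $t\ge t_0$, and put $\tilde\omega=\omega-\Lambda_j$.

By Lemma 3, we have $\tilde\omega=O(h)$ and $|u-\dot X_j|+|r-X_j|=O(Th)$. Also $r=1+O(T)$ and $u=O(T)$. Subtracting (6) from (2) and using (4), we obtain

$$u_t-\ddot X_j=-(P_t+rp)_m+2\tilde\omega+O(Th), \tag{16}$$

$$r^2\tilde\omega_t=\tfrac12(r^2P^2\omega_m)_m+O(Th). \tag{17}$$

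At time $t_0$, we have $\tilde\omega=O(Th)$ on the inner ring and $\tilde\omega=h/2+O(Th)$ on the outer ring. Brackets $\langle\cdot\rangle$ denote the average over $I$ with respect to $dm$.

**Step 1. The centre of mass.** By (17), $\frac d{dt}\int r^2\tilde\omega\,dm=O(Th)$. Hence $\langle\tilde\omega\rangle=h/4+O(Th)$. Averaging (16) and using (8), we find
$$\langle r\rangle''=\ddot X_j+h/2+O(Th)=\bar X''+O(Th).$$
At $t_0$, the difference $\langle r\rangle-\bar X$ is $O(Th^3)$ and its derivative is $O(Th^2)$. Therefore

$$|\langle r\rangle-\bar X|\le CTh^3\Theta^2. \tag{18}$$

**Step 2. Each ring stays thin.** Let $m_e$ be an endpoint of a ring, and let $m$ lie between $m_e$ and the peak of $P^0$ on that ring. By monotonicity of $P^0$, we have $|m-m_e|\le C\ell P^0(m)$. Integrating (12) gives

$$P(m)\ge P(m_e)+\tfrac12(P^0(m)-\varepsilon)-C\ell P^0(m)\ge P(m_e)+\tfrac14P^0(m)-\tfrac\varepsilon2. \tag{19}$$

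Let the *bridge* $I_0=[m_-,m_+]$ consist of the filler and the two adjacent end pieces of the rings on which $P^0\le4\varepsilon$. Let $I_1$ and $I_2$ be the remaining parts of the inner and outer rings. Denote their peaks by $m_1,m_2$ and their averages by $\langle\cdot\rangle_1,\langle\cdot\rangle_2$. Then $|I_0|=O(\varepsilon)$ and $|I_1|,|I_2|=1+O(T)$.

Set $\Pi(t)=\min_{I_0}P$. From (12) and (19) we get

$$P=\Pi+O(\varepsilon)\ \text{ on }I_0,\qquad P\ge\tfrac18P^0\ \text{ on }I_1\cup I_2,\qquad P\ge\Pi\ \text{ on }[m_1,m_2]. \tag{20}$$

In particular, the radial widths $\int_{I_i}dm/P$ for $i=1,2$ are at most $C\ell$.

Call $t$ a *contact time* if $\Pi(t)\ge\sqrt\varepsilon$. At a contact time the bridge has width $O(\sqrt\varepsilon)$, so the whole body has width at most $C\ell$.

**Step 3. Contact causes friction.** Put
$$Q(t)=\min_{c\in\mathbb R}\int_I(\tilde\omega-c)^2dm,\qquad H(t)=\int_IP^2\omega_m^2\,dm .$$
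For any constant $c=O(h)$, equation (17) gives
$$\frac d{dt}\int r^2(\tilde\omega-c)^2dm+\int r^2P^2\omega_m^2dm=O(Th^2).$$
Together with the values of $\tilde\omega$ at $t_0$, this yields, for $t_0\le t'\le t$,

$$Q(t_0)\le\big(\tfrac18+CT\big)h^2,\qquad Q(t)\le Q(t')+CTh^2,\qquad\int_{t_0}^TH\,dt\le Ch^2. \tag{21}$$

For $m\in I_i$, $i=1,2$, we use Cauchy–Schwarz, (20) and the monotonicity of $P^0$ to get
$$|\omega(m)-\omega(m_i)|^2\le 64H\,\Big|\int_m^{m_i}\frac{dm'}{(P^0)^2}\Big|\le\frac{C\ell H}{P^0(m)} .$$
Hence $\int_{I_i}|\omega-\omega(m_i)|^2dm\le C\ell^2H$. At a contact time we also have
$$|\omega(m_2)-\omega(m_1)|^2\le H\int_{m_1}^{m_2}\frac{dm}{P^2}\le\frac{C\ell H}{\Pi}.$$

Since $\Pi\le C/\ell$, it follows that $\Pi Q\le C\ell H+o(1)$ at contact times. At all other times $\Pi Q=o(1)$. Thus, for small $\varepsilon$,

$$\int_{t_0}^T\Pi\,Q\,dt\le C\ell h^2. \tag{22}$$

**Step 4. The angular velocities equalize.** Define
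$$G=\langle r\rangle_2-\langle r\rangle_1>0,\qquad Z=\dot G-\frac{P(m_-)}{|I_1|}-\frac{P(m_+)}{|I_2|}.$$
Average (16) over $I_1$ and over $I_2$. The flux $P_t+rp$ vanishes on $\partial I$, and $rp=O(\ell)$. Therefore
$$\dot Z=2(\langle\omega\rangle_2-\langle\omega\rangle_1)+O(Th).$$
By Jensen's inequality,
$$Q\ge\frac{|I_1||I_2|}{|I_1|+|I_2|}\,(\langle\omega\rangle_2-\langle\omega\rangle_1)^2 .$$
With (20) and (21), this gives

$$\dot Z\le\sqrt{8Q}+CTh,\qquad \dot G\le Z+3\Pi+o(1). \tag{23}$$

By (8) and Lemma 3(b),
$$G(t_0)=h^3\big(\tfrac{11}{24}+O(T)\big),\qquad Z(t_0)=h^2(-1+O(T)).$$
From (21) and (23) we have $\dot Z\le(1+CT)h$. Hence $Z\le h^2(\theta+CT)$ for $-1\le\theta\le0$. Integrating the second inequality in (23), we obtain
$$0<G(\bar s)\le h^3\big(\tfrac{11}{24}-\tfrac12+CT\big)+3\int_{t_0}^{\bar s}\Pi\,dt+o(1).$$

Thus $\int_{t_0}^{\bar s}\Pi\,dt\ge h^3/100$. By (22), there is a time in $[t_0,\bar s]$ at which $Q\le C\ell/h=Ch^4$. Then (21) gives $Q\le CTh^2$ for all $t\ge\bar s$, and so $\dot Z\le C\sqrt T\,h$ for those times. Altogether,

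$$Z\le h^2\big(-\theta_-+C\sqrt T\,\Theta\big)\qquad(t\ge t_0). \tag{24}$$

**Step 5. The rings stay together.** Given $t\ge t_0$, let $t'$ be the last contact time in $[t_0,t]$, or $t'=t_0$ if there is none. In the first case $G(t')\le C\ell$. In the second, $G(t')$ is given in Step 4. In both cases
$$G(t')\le h^3\big(\tfrac12\theta_-(t')^2+CT\big).$$
On $(t',t]$ we have $\dot G\le Z+o(1)$. Integrating (24) yields
$$G(t)\le h^3\big(\tfrac12\theta_-^2+C\sqrt T\,\Theta^2\big).$$

By Step 2, the body lies within distance $\frac12G+C\ell$ of the point $\frac12(\langle r\rangle_1+\langle r\rangle_2)$. That point differs from $\langle r\rangle$ by at most $CTG+o(1)$. Combining this with (18) and $\Theta^2\le C(1+\theta^2)$ proves (9). $\square$

## 7. The limit $\varepsilon\to0$

We return to the original normalization of the density. Extend the approximate solution $(\rho_\varepsilon,\mathbf u_\varepsilon)$ by zero outside the fluid. Let $\mathbb M_\varepsilon$ and $\mathbf k_\varepsilon$ equal $\sqrt{\rho_\varepsilon}\nabla\mathbf u_\varepsilon$ and $\nabla\sqrt{\rho_\varepsilon}$ inside the fluid, and zero outside.

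**Bounds.** By Lemma 3, $\rho_\varepsilon\le CM_j/\ell_j$ and $|\mathbf u_\varepsilon|\le C$. The boundary terms in Lemma 1 are $o(1)$. So are the mass, momentum and entropies of the filler when it is inserted. The initial entropies converge by dominated convergence, since $|P_0'|^2/(P_0+\varepsilon)\le|P_0'|^2/P_0$.

Thus (E2) holds up to $o(1)$, with $\mathbb M_\varepsilon$ and $\mathbf k_\varepsilon$ in place of $\mathbb M$ and $\nabla\sqrt\rho$. In particular, $\mathbb M_\varepsilon$ is bounded in $L^2_{t,x}$ and $\mathbf k_\varepsilon$ is bounded in $L^\infty_tL_x^2$.

**Compactness.** Let $\chi$ be smooth and vanish near $0$. For small $\varepsilon$, the function $\chi(\rho_\varepsilon)$ vanishes near the free boundaries, and also on the filler at time $t_0$. Dropping the subscript and writing $\Sigma=\rho D\mathbf u-p\,\mathrm{Id}$, we have
$$
\partial_t\chi(\rho)=-\mathbf u\cdot\nabla\chi(\rho)-\rho\chi'(\rho)\operatorname{div}\mathbf u,
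$$
$$
\chi(\rho)\partial_t\mathbf u=-\chi(\rho)\,\mathbf u\cdot\nabla\mathbf u+\operatorname{div}\Big(\frac{\chi(\rho)}\rho\Sigma\Big)-\Sigma\,\nabla\frac{\chi(\rho)}\rho .
$$

It follows that $\chi(\rho_\varepsilon)$ is bounded in $L^\infty_tH^1_x\cap H_t^1L_x^2$. Likewise $\chi(\rho_\varepsilon)\mathbf u_\varepsilon$ is bounded in $L^2_tH^1_x\cap H^1_tH_x^{-2}$. By the Aubin–Lions lemma and a diagonal argument over $\chi$, there is a sequence $\varepsilon\to0$ along which:

- $\rho_\varepsilon\to\rho$ almost everywhere, and in $L^2_x$ uniformly in $t$;
- $\mathbf u_\varepsilon\to\mathbf u$ almost everywhere on $\{\rho>0\}$;
- $\mathbb M_\varepsilon$ and $\mathbf k_\varepsilon$ converge weakly in $L^2_{t,x}$.

Set $\mathbf u=0$ on $\{\rho=0\}$. Every continuous function of $(\rho_\varepsilon,\mathbf u_\varepsilon)$ that vanishes at zero density then converges strongly in all $L^q$, $q<\infty$.

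The jumps of $\sqrt{\rho_\varepsilon}$ at the free boundaries tend to zero, so the limit of $\mathbf k_\varepsilon$ is $\nabla\sqrt\rho$. The limit density is radial, vanishes near the origin and belongs to $C_tL_x^2\cap L_t^\infty H_x^1$. It is therefore continuous. By Lemma 4, it is supported in (9).

**The equations.** The free boundaries move with the fluid and carry no stress. Hence (1) and the local energy identity hold for the approximations in distributions on the whole plane, up to a measure of mass $o(1)$ at $t=t_0$. The identity defining $\mathbb M$ in (E1) holds up to a boundary measure of mass $o(1)$.

Up to errors of the same kind, the two distributions in (E4) equal
$$-\rho_\varepsilon D\mathbf u_\varepsilon:\nabla(\varphi'(\mathbf u_\varepsilon))\qquad\text{and}\qquad\rho_\varepsilon\mathbf u_\varepsilon\otimes\nabla(\psi(\mathbf u_\varepsilon)),$$
computed inside the fluid. Their $L^1$ norms obey the required bounds with $K\le C\mathcal E_{1/2}(-T)+o(1)$.

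Apart from the dissipation in (E3), every term in (E1), (E3) and (E4) is a strongly convergent factor times at most one weakly convergent factor, or a derivative of such a product. These terms pass to the limit. The quadratic terms in (E2) and the dissipation in (E3) are weakly lower semicontinuous.

Finally, replace the weak limit $\mathbb M$ by $\mathbb M\mathbf 1_{\{\rho>0\}}$. This changes no equation and can only decrease the dissipation. The limit is therefore an entropy solution $U_j$.

**Agreement for $t\le0$.** There are countably many pairs, so a further diagonal argument gives one sequence $\varepsilon\to0$ that works for all of them. For $t\le0<t_0$, the approximation of ring $i$ is a single body that does not depend on its partner. By Lemma 3(b), the two rings of a pair stay in disjoint annuli independent of $\varepsilon$. Each ring therefore has its own limit $V_i$, and $U_j=V_j+V_{j+1}$ for $t\le0$.

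This completes the proof of Proposition 2, and hence of the Theorem. $\blacksquare$
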